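\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\def\A{\mathbb{A}} \def\C{\mathbb{C}} \def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}}
\def\F{\mathbb{F}} \def\E{\mathbb{E}} \def\T{\mathbb{T}}
\def\GL{\mathrm{GL}} \def\SL{\mathrm{SL}} \def\PGL{\mathrm{PGL}}
\def\N{\mathrm{N}} \def\Fr{\mathrm{Fr}} \def\tr{\operatorname{tr}}
\def\cO{\mathcal{O}} \def\cC{\mathcal{C}} \def\cJ{\mathcal{J}} \def\cR{\mathcal{R}}
\def\cS{\mathcal{S}} \def\cY{\mathcal{Y}} \def\cG{\mathcal{G}} \def\cL{\mathcal{L}}
\def\cB{\mathcal{B}} \def\cM{\mathcal{M}}
\def\fd{\mathfrak{d}} \def\fm{\mathfrak{m}} \def\fn{\mathfrak{n}} \def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}} \def\fq{\mathfrak{q}} \def\fr{\mathfrak{r}}
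\def\fP{\mathfrak{P}} \def\fM{\mathfrak{M}} \def\fI{\mathfrak{I}}
\def\ol{\overline}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Density theorems for toric periods on $\GL_2$]{Half-integral weight forms modulo $2$ and density theorems for toric periods on $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $\pi$ a cuspidal representation of $\PGL_2$ over $F$, holomorphic of parallel weight, whose Galois representation modulo some prime above $2$ is absolutely irreducible.
We prove the even half of Goldfeld's conjecture for $\pi$: among the quadratic twists with root number $+1$, ordered by conductor, those with nonzero central value have density one.
Consequently, if $L(1/2,\pi)\neq0$, the toric period is nonzero for almost every quadratic extension without a local obstruction.
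We also obtain simultaneous nonvanishing for any finite set of such representations.
The proof uses no Selmer groups or Euler systems.
It is based on families of half-integral weight forms over group rings and their Galois representations modulo $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $F$ be a totally real field with ad\`ele ring $\A$, and let $D$ be a quaternion algebra over $F$.
Suzuki and Wakatsuki \cite{SW} showed, over any number field, that a cuspidal representation of $D_\A^\times/\A^\times$ with nonzero central $L$-value has a nonzero toric period for infinitely many quadratic fields $E\subset D$.
One expects much more: apart from a set of fields of density zero, the period should vanish only for local reasons.
Through Waldspurger's formula, this is a form of Goldfeld's conjecture \cite{Go}.
We prove it for Hilbert modular forms of parallel weight which are residually irreducible at $2$.

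\subsection{Quadratic twists}

Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$.
Suppose that every archimedean component of $\pi$ is the discrete series of weight $2k\geq2$.
Its Hecke eigenvalues $\lambda_\fp$ are algebraic integers.
An isomorphism $\C\simeq\ol\Q_2$ determines a semisimple representation $\bar\rho_\pi\colon G_F\to\SL_2(\ol\F_2)$ with $\tr\bar\rho_\pi(\Fr_\fp)\equiv\lambda_\fp$, see \cite{Ta}.

\begin{cond}\label{cond}
The representation $\pi$ has parallel weight $2k\geq2$, and $\bar\rho_\pi$ is irreducible for some isomorphism $\C\simeq\ol\Q_2$.
\end{cond}

For example, every modular elliptic curve $A/F$ with $\mathrm{Gal}(F(A[2])/F)\simeq S_3$ satisfies this condition.
Nothing is assumed about the level, the coefficient field, or the components of $\pi$ above $2$.

We order quadratic characters $\chi$ of $\A^\times/F^\times$ by the norm of the conductor $\mathfrak f_\chi$.
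The number of $\chi$ with $\N\mathfrak f_\chi\leq X$ and prescribed components at finitely many places is asymptotic to a positive multiple of $X$ \cite{Wr}.
Our main result is as follows.

\begin{thm}\label{thm:main}
If $\pi$ satisfies Condition \ref{cond}, then
\[
\#\{\chi\mid \N\mathfrak f_\chi\leq X,\ \varepsilon(\tfrac12,\pi\otimes\chi)=1,\ L(\tfrac12,\pi\otimes\chi)=0\}=o(X).
\]
\end{thm}
\begin{proof}
In \S\ref{sec:reduction} we reduce this to Theorem \ref{thm:coeff}, which is proved in \S\ref{sec:count}.
\end{proof}

\begin{cor}\label{cor:sim}
Let $\pi_1,\dots,\pi_r$ satisfy Condition \ref{cond}, and suppose $\varepsilon(\frac12,\pi_i\otimes\chi_0)=1$ for all $i$.
Let $S$ be a finite set of places containing the archimedean places and the ramified places of all $\pi_i$.
Then $\prod_iL(\frac12,\pi_i\otimes\chi)\neq0$ for a density one subset of the quadratic characters $\chi$ which agree with $\chi_0$ on $S$.
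\end{cor}
\begin{proof}
The root numbers are constant on this family, and each $\pi_i$ excludes $o(X)$ characters.
\end{proof}

\subsection{Toric periods}

Let $\pi^D$ be an automorphic representation of $D^\times_\A$ with Jacquet--Langlands transfer $\pi$.
For a quadratic field $E\subset D$ with character $\eta_E$, put
\[
\mathcal P_E(\phi)=\int_{\A^\times E^\times\backslash\A_E^\times}\phi(h)\,dh,\qquad\phi\in\pi^D.
\]
Call $E$ \emph{unobstructed} if $\mathrm{Hom}_{E_v^\times}(\pi^D_v,\C)\neq0$ for every place $v$.
This is necessary for $\mathcal P_E\neq0$.

\begin{thm}\label{thm:toric}
Suppose that $\pi$ satisfies Condition \ref{cond} and $L(\frac12,\pi)\neq0$.
Then $\mathcal P_E\neq0$ for all but $o(X)$ of the unobstructed fields $E$ with $\N\mathfrak f_{\eta_E}\leq X$.
\end{thm}
\begin{proof}
If $E$ is unobstructed, the theorem of Tunnell and Saito \cite{Tu,Sa} says that $\varepsilon(\frac12,\pi_v)\varepsilon(\frac12,\pi_v\otimes\eta_{E_v})\eta_{E_v}(-1)$ is the Hasse invariant of $D_v$.
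The product over $v$ gives $\varepsilon(\frac12,\pi\otimes\eta_E)=1$.
By Waldspurger \cite{W2}, $\mathcal P_E\neq0$ exactly when $L(\frac12,\pi)L(\frac12,\pi\otimes\eta_E)\neq0$.
Now apply Theorem \ref{thm:main}.
\end{proof}

In the notation of \cite{SW}, a nonempty set $X(D,\mathcal E_S,\pi^D)$ is shown there to be infinite.
Under Condition \ref{cond} it has density one in $X(D,\mathcal E_S)$.

\subsection{The method}

By Waldspurger's work, we must show that almost all coefficients $C(\fd)$ of a half-integral weight eigenform are nonzero.
Write a typical index as $\fd=\fm\,\fp_1\cdots\fp_n\,\fq$, where $\fp_i$ and $\fq$ are primes whose Hecke eigenvalues are $2$-adic units.
We fix $\fm$ and rescale the form so that it is primitive at $2$.
The size of the scaling factor, which reflects the Tamagawa factors at $\fm$, plays no role.

Modulo $2$, a half-integral weight form has integral weight.
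Using this $n$ times, we arrange the tuples $(\fp_1,\dots,\fp_n)$ into cubes on which $C$ is an element of an integral group ring.
The reduction of this element is a linear function of a Frobenius trace at $\fq$.
The Galois representation in question is virtually of Heisenberg type, and its centre perturbs the reduction by a random multilinear expression.
Finally, we show that \emph{every} lift of such a random element to characteristic zero is nonzero at almost all vertices of the cube.

\subsection{Prior studies on nonvanishing}

Friedberg and Hoffstein \cite{FH} found infinitely many nonvanishing twists with prescribed local conditions.
This is the only nonvanishing theorem we use.
Over $\Q$, Ono and Skinner \cite{OS} obtained $\gg X/\log X$ such twists.
Ono \cite{On} and Kriz and Nordentoft \cite{KN} gained a power of $\log X$ under a hypothesis modulo $2$.
Kriz and Li \cite{KL} obtained a positive proportion for elliptic curves with a $3$-isogeny.

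The density one results known to us concern elliptic curves over $\Q$.
They combine Smith's theorems on $2^\infty$-Selmer groups \cite{Sm2,Sm3} with a converse theorem.
The converse is due to Burungale and Tian \cite{BT} in the CM case, and has been announced for all elliptic curves over $\Q$ by OpenAI \cite{OA}.
Theorem \ref{thm:main} is independent of these results, and covers all totally real fields, higher weights and arbitrary coefficient fields.
Corollary \ref{cor:sim} with $r=2$ is a case of a conjecture of Anandavardhanan and Prasad \cite[Conjecture 1.3]{AP}.
That it follows from Goldfeld's conjecture was pointed out, for elliptic curves, by Diaconu \cite{Di}.

Several ideas below have earlier sources.
Multiplication by a theta series modulo $2$ appears in \cite{Se,OS}.
Coefficients of least valuation, Hecke trace identities and binary cubes of twists are used in \cite{OA}, and congruences in group rings are the subject of \cite{KN}.
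Heisenberg governing fields and iterated differences on boxes of primes come from Smith \cite{Sm1,Sm2}.
Bella\"iche \cite{Be} studied coefficients modulo $p$ through images of pseudo-representations.

The argument does not treat reducible $\bar\rho_\pi$, non-parallel weights, Maass forms, or twists with root number $-1$.

\subsection{Organization of this paper}

In \S\ref{sec:prelim} we pass to Fourier coefficients.
The families over group rings are constructed in \S\ref{sec:families}, and their Galois images are studied in \S\ref{sec:galois}.
In \S\ref{sec:equi} we prove an equidistribution theorem for Frobenius elements and deduce the main theorem.
A result on zeros in group rings, used in \S\ref{sec:galois}, is proved in the self-contained \S\ref{sec:zeros}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $\fo$ be the ring of integers of $F$ and $F_+^\times$ the group of totally positive elements.
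Put $\cJ=F_+^\times\cdot(\A_f^\times)^2\subset\A_f^\times$, and let $\chi_\xi$ be the character of $F(\sqrt\xi)$.
The letter $\Sigma$ denotes a finite set of primes which contains the divisors of $2$ and of the different, and generates the narrow class group.
By class field theory,
\begin{equation}\label{eq:square}
\text{an element of $\cJ$ which is a square at $\Sigma$ and a unit elsewhere is a square.}
\end{equation}
Put $F_\Sigma=\prod_{v\in\Sigma}F_v$ and $U^\Sigma=\prod_{v\notin\Sigma}\fo_v^\times$.
For an ideal $\fn$ prime to $\Sigma$, let $y_\fn$ be a finite id\`ele generating $\fn$ and equal to $1$ at $\Sigma$.
Let $\cC_\Sigma$ be the Galois group of the compositum of the quadratic extensions of $F$ unramified at all primes outside $\Sigma$.
Its order is $\exp(O(|\Sigma|))$.

\subsection{Forms of half-integral weight}

We refer to \cite{Sh2} for the basic theory.
Let $\psi$ be the standard character of $\A/F$.
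We use the metaplectic extension of $\SL_2(\A)$ by the circle group.
For $t\in\A^\times$, let $\tilde t$ be the lift of $\mathrm{diag}(t,t^{-1})$ which acts in the Weil representation of $\psi$ by $\Phi(x)\mapsto|t|^{1/2}\Phi(tx)$.
A holomorphic genuine cusp form $\varphi$ of parallel weight $w=k+\frac12$ has expansions
\[
\varphi\bigl(\sm1x01\widetilde{y^{1/2}}\,\tilde t\,\bigr)=\N(y)^{w/2}|t|^w\sum_{\xi\in F_+^\times}c_\varphi(\xi,t)\,e^{2\pi i\tr\xi(x+iy)},\qquad t\in\A_f^\times,
\]
where $x,y\in F_\infty$ and $y\gg0$.
Suppose that $\mu_2(\A)$ acts on $\varphi$ through a Hecke character $\omega$ of finite order.
Invariance under the rational torus gives $c_\varphi(\xi,t)=\omega(t)a(\xi t^2)$ for a function $a$ on $\cJ$.

For $\omega$ unramified outside $\Sigma$, let $\cM(\omega,\Sigma)$ be the space of such $a$ with $\varphi$ spherical outside $\Sigma$.
By \eqref{eq:square}, $a$ extends to a $U^\Sigma$-invariant function on $\cJ U^\Sigma$.
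We extend it by zero to $\A_f^\times$.
The same convention applies to
\begin{equation}\label{eq:theta}
a^\theta(\xi t^2)=\sum_{b\in F\cap t^{-1}\widehat\fo,\ \ \xi-b^2\gg0}a\bigl((\xi-b^2)t^2\bigr).
\end{equation}

\begin{lem}\label{lem:forms}
Let $a\in\cM(\omega,\Sigma)$.
\begin{itemize}
\item[(1)] If $m\gg0$ is a $\Sigma$-unit and $\Omega\subset F_\Sigma^\times$ is compact and open, then $y\mapsto a(my)1_\Omega(y_\Sigma)$ lies in $\cM(\omega\chi_m,\Sigma)$.
\item[(2)] For $e\in F_\Sigma^\times$, the function $\fn\mapsto a^\theta(ey_\fn)$ is a finite linear combination of the eigenvalue systems of Hilbert cusp forms of parallel weight $k+1$ and character $\omega^{-1}\chi_{-1}$, unramified outside $\Sigma$.
\item[(3)] The values of $a$ lie in a finitely generated subgroup of $\C$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Conjugation by $\mathrm{diag}(m,1)$ rescales $\xi$ and multiplies $\tilde t$ by $\chi_m(t)$.
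Right translation by $\sm1b01$ with $b\in F_\Sigma$ multiplies $a(y)$ by $\psi(by_\Sigma)$.
Fourier inversion then produces $1_\Omega$.

(2) Let $\theta$ be the theta function of weight $\frac12$ attached to $1_{\widehat\fo}$.
The cusp form $\varphi\theta$ on $\SL_2(\A)$ has weight $k+1$ and coefficients $\omega\chi_{-1}(t)a^\theta(\xi t^2)$.
Extend it to the open subset $\GL_2(F)\A^\times\SL_2(\A)\prod_{v\notin\Sigma}\GL_2(\fo_v)$ of $\GL_2(\A)$, with central character $\omega^{-1}\chi_{-1}$, and by zero elsewhere.
This is well defined by \eqref{eq:square}.
The result is a holomorphic cusp form whose normalized Whittaker function is $a^\theta$.
Decompose it into eigenforms outside $\Sigma$.

(3) It suffices to consider finitely many $t$.
For each $t$, the coefficients of $\varphi\theta$ lie in a finitely generated group, by boundedness of denominators in integral weight \cite{Sh1}.
The expansion of $\theta$ has constant term $1$, so its formal inverse has integer coefficients.
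\end{proof}

\subsection{Reduction to Fourier coefficients}\label{sec:reduction}

We use \cite[Theorem B]{FH} in the following form.
If $\varepsilon(\frac12,\pi\otimes\chi)=1$, then $L(\frac12,\pi\otimes\chi')\neq0$ for some quadratic $\chi'$ agreeing with $\chi$ at any given finite set of places.

Let $S_0$ consist of the dyadic primes and the ramified primes of $\pi$.
The root number of $\pi\otimes\chi$ depends only on the components of $\chi$ at $S_0$ and at infinity.
There are finitely many possibilities, and we fix one with root number $1$.
Twisting does not change $\bar\rho_\pi$.
Hence we may assume that these components are trivial and that $L(\frac12,\pi)\neq0$.
For primes $v\notin S_0$, the representation $\pi_v$ remains a principal series.

The $\psi$-theta lift $\sigma$ of $\pi$ is a nonzero $\psi$-generic cuspidal representation, holomorphic of weight $k+\frac12$.
By Waldspurger \cite{W1,W3}, its $\xi$-th Whittaker coefficient is nonzero if and only if every $\sigma_v$ has the corresponding Whittaker model and $L(\frac12,\pi\otimes\chi_\xi)\neq0$.
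The local conditions hold whenever $\xi\gg0$ is a square at $S_0$, because $\sigma_v$ is an irreducible principal series at the other primes.

Extend the central character of $\sigma$ to a Hecke character $\omega$ of $2$-power order.
This is possible since the identity component of $\A^\times/F^\times$ is torsion-free.
Choose a set $S\supset S_0$ of the type $\Sigma$ above, outside which $\pi$ and $\omega$ are unramified.
Subdividing our family again, we restrict to $\xi\gg0$ lying in a fixed class $\xi_0(F_S^\times)^2$.
Take a factorizable $\varphi\in\sigma$ which has lowest weight at infinity, is spherical outside $S$, and is not killed by the $\xi_0$-th Whittaker functional at $S$.
Let $a\in\cM(\omega,S)$ be its coefficient function.

For $\fp\notin S$ with uniformizer $\varpi_\fp$, we have $a(y)=0$ unless $y_\fp$ is integral.
For integral $y_\fp$ we have the Hecke relation
\begin{equation}\label{eq:hecke}
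\omega(\fp)a(\varpi_\fp^2y)+\Bigl(\frac{y_\fp}{\fp}\Bigr)\N\fp^{k-1}a(y)+\omega(\fp)^{-1}\N\fp^{2k-1}a(\varpi_\fp^{-2}y)=\lambda_\fp a(y).
\end{equation}
For an ideal $\fn$ prime to $S$, put $C(\fn)=a(y)$ if there is $y\in\cJ$ with $y_S=\xi_0$ which generates $\fn$ away from $S$.
Otherwise put $C(\fn)=0$.
This is well defined by \eqref{eq:square}.

For $\xi$ in our class, let $\fd$ be the product of the primes outside $S$ at which $\xi$ has odd valuation.
We call such ideals \emph{admissible}.
The ideal $\fd$ determines $\chi_\xi$ and divides its conductor.
By the local form of \eqref{eq:hecke}, a nonzero spherical Whittaker function does not vanish at the least integral element of its square class.
Uniqueness of Whittaker models therefore gives
\[
C(\fd)\neq0\iff L(\tfrac12,\pi\otimes\chi_\xi)\neq0 .
\]
Thus Theorem \ref{thm:main} follows from the next statement.

\begin{thm}\label{thm:coeff}
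The number of admissible $\fd$ with $\N\fd\leq X$ and $C(\fd)=0$ is $o(X)$.
\end{thm}

Identify $\C$ with $\ol\Q_2$ as in Condition \ref{cond}.
Fix a finite extension of $\Q_2$ containing the values of $a$ and $\omega$ and all $\lambda_\fp$.
Let $\cO$ be its valuation ring, $\varpi$ a uniformizer, and $\F$ the residue field.
We assume that $\F$ contains the eigenvalues of $\bar\rho_\pi$.
By Lemma \ref{lem:forms}(3), the valuations of the $C(\fn)$ are bounded below.

Let $K_1$ be the field cut out by $\bar\rho_\pi$.
Call $g\in G_F$ \emph{good} if $\tr\bar\rho_\pi(g)\neq0$, that is, if $\bar\rho_\pi(g)$ has odd order greater than $1$.
A prime outside $S$ is good if its Frobenius is.
Choose an open subgroup $U_S\subset\prod_{v\in S}(\fo_v^\times)^2$ under which $a$ is invariant.
A good prime is \emph{special} if it has a totally positive generator lying in $U_S$; we fix one such generator.
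The commutator subgroup of $\bar\rho_\pi(G_F)$ contains a nontrivial element of odd order (see \S\ref{sec:structure}).
Hence special primes form a Chebotarev set of positive density.

\subsection{Group rings and Heisenberg groups}

For a finite $\F_2$-vector space $V$, put $\Delta=\mathrm{Hom}(V,\pm1)$ and $\Lambda=\Lambda(V)=\cO[\Delta]$.
We regard $\Lambda$ as a ring of $\cO$-valued functions on $V$.
Then
\begin{equation}\label{eq:glue}
\Lambda(V\oplus\F_2)=\{(\phi_0,\phi_1)\in\Lambda(V)^2\mid\phi_0\equiv\phi_1\bmod2\Lambda(V)\}.
\end{equation}
Put $\ol\Lambda=\Lambda/\varpi\Lambda$, and let $\fI=\fI(V)$ be the augmentation ideal of $\F_2[\Delta]\subset\ol\Lambda$.
An element of $\ol\Lambda$ is \emph{$\epsilon$-regular} if each of its lifts to $\Lambda$ vanishes at no more than $\epsilon|V|$ points.

\begin{lem}\label{lem:heis}
Let $R$ be a ring with $2=0$, and $J$ an ideal all of whose elements have square zero.
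Every $h\in\SL_2(R)$ with $h\equiv1\bmod J$ is uniquely of the form $z\sm10c1\sm1b01$ with $z\in1+J$ and $b,c\in J$.
The map $h\mapsto(b,c)$ is a homomorphism.
In particular, $h^2$ is a scalar of order at most $2$.
\end{lem}
\begin{proof}
Take $z$ to be the upper left entry, and note that $z^2=1$.
Then use the identity $\sm1b01\sm10c1=(1+bc)\sm10c1\sm1b01$.
\end{proof}

A group on $d$ generators in which all squares are central of order at most $2$ has order $\exp(O(d^2))$.
We will use this bound several times.

\section{Families of half-integral weight forms}\label{sec:families}

\subsection{Boxes and their Galois representations}

Let $\fm$ be squarefree and prime to $S$, and put $\Sigma_0=S\cup\{\fp\mid\fm\}$.
We write $[\,\cdot\,]$ for classes in $\cC_{\Sigma_0}$.
For $\kappa\in\cC_{\Sigma_0}$, call $(\fm,\kappa)$ \emph{relevant} if $\fm\fn$ is admissible for some $\fn$ of class $\kappa$.

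In that case $C(\fm\fn')\neq0$ for some $\fn'$ of class $\kappa$.
Indeed, \cite{FH} gives a nonvanishing twist with the same components at $\Sigma_0$ and at infinity.
Its index is $\fm\fn'$, and $[\fn']=[\fn]$ by Artin reciprocity.
We define
\[
c(\fn)=\begin{cases}\nu\,C(\fm\fn)&\text{if $\fn$ is prime to $\Sigma_0$ and $[\fn]=\kappa$,}\\0&\text{otherwise,}\end{cases}
\]
where the scalar $\nu$ is chosen so that $c$ is $\cO$-valued and some value is a unit.

Consider $2n$ distinct special primes $\fp_{i,0},\fp_{i,1}\notin\Sigma_0$ $(1\leq i\leq n)$ with $[\fp_{i,0}]=[\fp_{i,1}]$.
Let $\Sigma$ be the union of $\Sigma_0$ and these primes.
For $x\in V=\F_2^n$, put $\fP_x=\prod_i\fp_{i,x_i}$, and let $p_x$ be the product of the chosen generators.
We call these data a \emph{box} of rank $n$ if the function
\[
\mathbf c(\fn)\colon x\longmapsto c(\fP_x\fn)
\]
belongs to $\Lambda$ for every $\fn$ prime to $\Sigma$.
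Define $\delta\colon G_F\to\Delta$ by $\delta(g)(x)=\chi_{p_x/p_0}(g)$.
The inertia groups at the primes of the box map onto a generating set of $\Delta$.

\begin{thm}\label{thm:family}
To each box one can attach a finite local $\Lambda/2\Lambda$-algebra $R$ with residue field $\F$, a representation $\rho\colon G_F\to\GL_2(R)$ unramified outside $\Sigma$, and a $\Lambda$-linear map $\ell\colon R\to\Lambda/2\Lambda$ with the following properties.
\begin{itemize}
\item[(1)] We have $\det\rho=\omega^{-1}\delta$. The Frobenius twist of the residual representation is $\bar\rho_\pi$.
\item[(2)] The square of every element of $R$ lies in the image of $\cO$.
\item[(3)] For $\fn$ prime to $\Sigma$, we have $\mathbf c(\fn)\equiv\ell(T_\fn)\bmod2\Lambda$. Here $T_\fp=\tr\rho(\Fr_\fp)$, and $T_\fn$ is defined by the Hecke recursion with determinant $\det\rho$.
\end{itemize}
\end{thm}

We write $R_0,\rho_0,\ell_0,T^0_\fn$ for the objects attached to the box of rank $0$.

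\begin{prop}\label{prop:tile}
Let $P_1,\dots,P_n$ be disjoint nonempty finite sets of special primes outside $\Sigma_0$.
There are disjoint boxes $\prod_i\{\fp_{i,0},\fp_{i,1}\}$ which cover $\prod_iP_i$, apart from a proportion at most $\exp(O_n(|\Sigma_0|^2))/\min_i|P_i|$.
\end{prop}
\begin{proof}
Take a box of rank $j<n$, with associated $R$ and $\rho$.
By (2), the ideal $J=\{r\mid r^2=0\}$ has index at most $|\cO/2\cO|$.
The $2$-group $\rho(G_{K_1})$ has $O(|\Sigma|)$ generators by Kummer theory.
Its elements of determinant $1$ which are congruent to $1$ modulo $J$ form a subgroup of index $O_n(1)$.
That subgroup therefore has $O_n(|\Sigma|)$ generators.
Lemma \ref{lem:heis} gives $|\rho(G_F)|\leq\exp(O_n(|\Sigma_0|^2))$.

Sort the primes $\fp\in P_{j+1}$ by the value of $([\fp],T_\fp)$, and pair them off within each class.
At most one prime in each class is left over.
For a pair $\fp,\fp'$, property (3) gives $\mathbf c(\fp\fn)\equiv\mathbf c(\fp'\fn)\bmod2\Lambda$ whenever $\fn$ is prime to $\Sigma$ and to $\fp\fp'$.
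By \eqref{eq:glue}, adjoining the pair gives a box of rank $j+1$.
Induction on $j$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

Choose $m\gg0$ generating $\fm$ away from $S$.
Let $\Omega\subset F_\Sigma^\times$ consist of the elements which lie in $m^{-1}\xi_0U_S$ at $S$, are units at $\Sigma\setminus S$, and have Artin symbol $\kappa[\fP_0]$ in $\cC_{\Sigma_0}$.
By Lemma \ref{lem:forms}(1),
\[
a_x(y)=\nu\,a(mp_xy)\,1_\Omega(y_\Sigma)
\]
defines an element of $\cM(\omega\chi_{mp_x},\Sigma)$.
Write $\mathbf a=(a_x)_{x\in V}$.

Suppose that $y\in\cJ$ generates $\fn$ away from $\Sigma$ and that $y_\Sigma\in\Omega$.
Since $\cJ$ has trivial image in $\cC_{\Sigma_0}$, we get $[\fP_x\fn]=\kappa$, and so $\mathbf a(y)=\mathbf c(\fn)$.
Conversely, such a $y$ exists if $\mathbf c(\fn)\neq0$.
By \eqref{eq:square}, $y_\Sigma$ is unique modulo $U=U_S\prod_{v\in\Sigma\setminus S}(\fo_v^\times)^2$.
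Thus $\mathbf a$ is $\Lambda$-valued and $\mathbf c(\fn)=\sum_e\mathbf a(ey_\fn)$, where $e$ runs over representatives of $\Omega/U$.
Put $\mathbf h(\fn)=\sum_e\mathbf a^\theta(ey_\fn)$.
The terms $\pm b$ in \eqref{eq:theta} are equal, so
\[
\mathbf h(\fn)\in\Lambda,\qquad\mathbf h(\fn)\equiv\mathbf c(\fn)\bmod2\Lambda .
\]

By Lemma \ref{lem:forms}(2), $\mathbf h(\fn)(x)=\sum_f\beta_{x,f}\lambda_f(\fn)$, where $f$ runs over finitely many eigenforms of character $\omega^{-1}\chi_{-mp_x}$.
Let $\T\subset\prod_{x,f}\ol\Z_2$ be the $\Lambda$-algebra generated by the elements $T_\fn=(\lambda_f(\fn))_{x,f}$.
They satisfy
\[
T_\fp T_\fn=T_{\fp\fn}+d_\fp T_{\fn/\fp},\qquad d_\fp=\omega^{-1}\chi_{-mp_0}(\fp)\,\N\fp^k\,\delta(\Fr_\fp)\in\Lambda,
\]
with $T_{\fn/\fp}=0$ if $\fp\nmid\fn$.
Hence the $T_\fn$ span $\T$ over $\Lambda$, and the $\beta_{x,f}$ define a $\Lambda$-linear map $\ell\colon\T\to\Lambda$ with $\ell(T_\fn)=\mathbf h(\fn)$.
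Put
\[
R=\T/\{T\mid\ell(T\T)\subset2\Lambda\}.
\]
Modulo $2\T$ we have
\[
\omega(\fp)T_\fp^2T_\fn\equiv\omega(\fp)T_{\fp^2\fn}+1_{\fp\nmid\fn}\,\delta(\Fr_\fp)T_\fn+\omega(\fp)^{-1}T_{\fn/\fp^2}.
\]
Compare this with \eqref{eq:hecke} at $mp_xy$.
For $\fp\nmid\fn$, the residue symbol there is $\pm\delta(\Fr_\fp)$ as a function of $x$.
It follows that $T_\fp^2=\omega(\fp)^{-1}\lambda_\fp$ in $R$.
Squaring is a ring endomorphism of $R$, so (2) holds.
Consequently $R$ is either zero or local with residue field $\F$.

The Galois representations of the forms $f$ \cite{Ta} have trace in $\T$ by Chebotarev's theorem.
They give a two-dimensional determinant with values in $R$, in the sense of \cite{Ch}.
If $R\neq0$, its residual trace is $(\tr\bar\rho_\pi)^{1/2}$ and its residual determinant is $1$.
It is thus residually absolutely irreducible, and comes from a representation $\rho$ by \cite[Theorem 2.22]{Ch}.

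Finally, $R_0\neq0$ by the choice of $\nu$.
For a general box, $c(\fP_0\fn)\equiv\ell_0(T^0_{\fP_0}T^0_\fn)$.
Here $T^0_{\fP_0}$ is a unit, and the $T^0_\fn$ with $\fn$ prime to $\Sigma$ span $R_0$ by Chebotarev's theorem.
So some $c(\fP_0\fn)$ is a unit, and $R\neq0$. \qed

\section{Traces modulo $2$}\label{sec:galois}

From now on we reduce $R$, $\rho$ and $\ell$ modulo $\varpi$, keeping the notation.
Thus $\det\rho=\delta$, and $\ell$ has values in $\ol\Lambda$.

\begin{thm}\label{thm:traces}
For every $\epsilon>0$ there is $n=n(\epsilon,\cO)$ with the following property.
Take any relevant pair and any box of rank $n$.
Let $g$ be Haar-random among the good elements of $G_F$ with $[g]=\kappa[\fP_0]$.
Then $\ell(\tr\rho(g))$ is $\epsilon$-regular with probability at least $1-\epsilon$.
\end{thm}

The statement is understood to be empty if there is no such $g$.
It is essential that $n$ is independent of $\fm$ and of the size of $R$.

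\subsection{Structure of the image}\label{sec:structure}

Let $\cR$ be a finite local $\F$-algebra with residue field $\F$, whose maximal ideal $\fM$ consists of elements of square zero.
Let $\Gamma\subset\SL_2(\cR)$ be a subgroup whose reduction $\ol\Gamma$ is absolutely irreducible, with eigenvalues in $\F$.
Let $\Gamma_1$ be the kernel of reduction, $Z\subset\Gamma_1$ the group of scalars, and $\F_0$ the trace field of $\ol\Gamma$.
Call $g\in\Gamma$ good if $\tr g$ is a unit.

By Dickson's classification \cite[II.8.27]{Hu}, either $\ol\Gamma$ is dihedral of twice odd order, or $\ol\Gamma\simeq\SL_2(\F_0)$ with $|\F_0|\geq4$.
In both cases its Sylow $2$-subgroups have exponent $2$ and its involutions are conjugate.

After conjugation, $\Gamma$ contains an element $g_0=\mathrm{diag}(\alpha,\alpha^{-1})$ with $\alpha\in\F^\times$, $\alpha\neq1$.
Some involution of $\ol\Gamma$ inverts $g_0$.
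By the Schur--Zassenhaus theorem, it has a lift $j\in\Gamma$ which inverts $g_0$.
Then $j$ is antidiagonal, so $j^2=1$.

For $g=\sm abcd\in\GL_2(\cR)$ and $v={}^t(v_1,v_2)\in\F^2$, put
\[
g*v=\sm{a^2}{b^2}{c^2}{d^2}v\in\F^2,\qquad X_v=\sm0{v_1}{v_2}0,\qquad y(g,v)=acv_1+bdv_2.
\]
Matrix multiplication gives
\begin{equation}\label{eq:conj}
gX_vg^{-1}=(\det g)^{-1}\bigl(X_{g*v}+y(g,v)\bigr).
\end{equation}

Choose an $\F_0$-form $M\subset\F^2$ stable under the action $*$ of $\ol\Gamma$.
Scale it so that the pairing $\langle v,v'\rangle=v_1v_2'+v_2v_1'$ is $\F_0$-valued on $M$.
Then
\[
q(v)=v_1v_2=\langle v,g_0*v\rangle/(\alpha^2+\alpha^{-2})
\]
is also $\F_0$-valued on $M$.
For $g\in\Gamma$ and $v\in M$, we have
\begin{equation}\label{eq:ysq}
y(g,v)^2=q(g*v)+q(v)\in\F_0.
\end{equation}

Lemma \ref{lem:heis} embeds $\Gamma_1/Z$ in $\fM\oplus\fM=\fM\otimes_{\F_0}M$.
By \eqref{eq:conj}, the image is stable under the action of $\ol\Gamma$ on $M$.
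Since $\ol\Gamma$ generates the ring $\mathrm{End}_{\F_0}(M)$, the image is $\cS\otimes M$ for an $\F_0$-subspace $\cS\subset\fM$.
Let $\cY$ be the additive group generated by the $y(g,v)$ with $g\in\Gamma$ and $v\in M$.
It is an $\F_0$-vector space.
Put
\[
Z_1=\langle1+sy\mid s\in\cS,\ y\in\cY\rangle .
\]

\begin{lem}\label{lem:centre}
We have $\cS\subset\cY$ and $Z_1\subset Z\cap[\Gamma,\Gamma_1]$.
The projection $Z\to Z/Z_1$ extends to a homomorphism $\zeta\colon\Gamma\to Z/Z_1$.
If $\F_0=\F_2$, then $\cY=\cS$.
\end{lem}
\begin{proof}
For $s\in\cS$ and $v\in M$, put $e(s,v)=1+sX_v$.
A scalar multiple of $e(s,v)$ lies in $\Gamma_1$, and its commutator with $g_0$ is $e(s,g_0*v-v)$.
As $g_0-1$ is invertible on $M$, every $e(s,v)$ lies in $[\Gamma,\Gamma_1]$.
For $g\in\Gamma$ we have
\begin{gather*}
e(s,v)e(s,v')=e(s,v+v'),\qquad e(s,v)e(s',v)=(1+ss'q(v))\,e(s+s',v),\\
g\,e(s,v)\,g^{-1}=(1+sy(g,v))\,e(s,g*v),\qquad y(e(s',v'),v)=s'\langle v,v'\rangle .
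\end{gather*}
The second line proves the first assertion.

Let $N$ be generated by $Z_1$ and the $e(s,v)$.
These relations show that $N$ is normal in $\Gamma$ and that $N/Z_1$ is a quotient of $\cS\otimes M$.
It also maps onto $\Gamma_1/Z=\cS\otimes M$.
Hence $\Gamma_1=NZ$ and $N\cap Z=Z_1$, so $\Gamma/N$ is a central extension of $\ol\Gamma$ by $Z/Z_1$.
Because $j^2=1$ and all involutions of $\ol\Gamma$ are conjugate, the preimage of a Sylow $2$-subgroup has exponent $2$.
The extension therefore splits over that subgroup, and so it splits by Gasch\"utz's theorem \cite[I.17.4]{Hu}.
This gives $\zeta$.

If $\F_0=\F_2$, then $\Gamma$ is generated by $g_0$, $j$, $Z$ and the $e(s,v)$.
We have $y(g,v)=0$ for monomial $g$, and $y(gh,v)=y(g,h*v)+y(h,v)$.
Hence $\cY=\cS$.
\end{proof}

Let $\F[Z_1]$ denote the linear span of $Z_1$ in $\cR$, and $\Gamma^2$ the subgroup generated by squares.

\begin{lem}\label{lem:span}
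Let $g_1,\dots,g_r,h_1,\dots,h_s\in\Gamma$, where the $h_i$ are good and $\prod g_i\equiv\prod h_i\bmod\Gamma^2$.
Then $\prod\tr g_i\in\bigl(\prod\tr h_i\bigr)\F[Z_1]$.
\end{lem}
\begin{proof}
Let $g$ be good.
Its $2$-part lies in $\Gamma_1$ and commutes with its odd part, which is residually regular.
So the $2$-part is conjugate to $\mathrm{diag}(z,z^{-1})$ with $z\in1+\fM$, and this is the scalar $z$.
Thus $\tr g\in\F^\times\zeta(g)$.

Next let $g$ be not good.
If $h$ and $gh$ are good, then so is $gh^{-1}$.
In that case the identity
\[
\tr g\,\tr h=\tr(gh)+\tr(gh^{-1})
\]
gives $\tr g\in\zeta(g)\F[Z_1]$.
Such an $h$ exists if $g\in\Gamma_1$.
It always exists if $\ol\Gamma=\SL_2(\F_0)$ with $|\F_0|\geq4$, since then fewer than half of the elements have trace zero.

There remain the reflections in the dihedral case.
An even number of the $g_i$ are reflections.
For two reflections $g,g'$, the same identity gives $\tr g\,\tr g'\in\zeta(gg')\F[Z_1]$.
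As $\zeta$ is trivial on $\Gamma^2$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:walk}
Let $f\colon\cR\to\F$ be linear and not identically zero on $Z_1$, and let $r\geq1$.
For all $z\in Z_1$ outside a proportion $2\cdot16^{-r}$, there are $s_i\in\cS$ and $y_i\in\cY$ with $f\bigl(z\prod_{i=1}^r(1+s_iy_i)\bigr)\neq0$.
\end{lem}
\begin{proof}
Let $A$ be the operator on functions on $Z_1$ which averages over translation by $1+sy$, for $(s,y)\in\cS\times\cY$.
The map $y\mapsto1+sy$ is a homomorphism.
So the eigenvalue of $A$ at a character $\vartheta$ is the density in $\cS$ of
\[
\cS_\vartheta=\{s\mid\vartheta(1+s\cY)=1\}.
\]
We claim that it is at most $\frac14$ when $\vartheta\neq1$.
The form $\vartheta(1+ss')$ on $\cS$ is alternating.
If it is nontrivial, its radical has index at least $4$ and contains $\cS_\vartheta$.
If it is trivial, then $\cY\neq\cS$, so $|\F_0|\geq4$.
In this case \eqref{eq:ysq} and the identity
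\[
(1+sy)(1+s'y)=(1+(s+s')y)(1+ss'y^2)
\]
show that $\cS_\vartheta$ is a proper $\F_0$-subspace.
This proves the claim.

Let $P$ be the support of $f$ on $Z_1$, and $\mu>0$ its density.
For $z\in P$ and fixed $s$, the additive function $y\mapsto f(zsy)$ takes the nonzero value $f(z)$ at most half the time.
Hence
\[
\mu/2\leq\langle A1_P,1_P\rangle\leq\mu^2+(\mu-\mu^2)/4,
\]
which gives $\mu\geq\frac13$.
The zero set of $A^r1_P$ therefore has density at most $\|A^r1_P-\mu\|_2^2/\mu^2\leq2\cdot16^{-r}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:traces}}

Choose $r$ with $2\cdot16^{-r}\leq\epsilon/2$.
Let $n$ be given by Theorem \ref{thm:zeros} for $r$ and $\epsilon/2$.

After conjugation, $\rho$ and $\rho_0$ have the same reduction.
They define a representation $\tilde\rho$ over $\cR=R\times_\F R_0$, where $\Delta$ acts trivially on $R_0$.
We regard $\ell$ and $\ell_0$ as functions on $\cR$, and apply \S\ref{sec:structure} to $\Gamma=\tilde\rho(\ker\delta)$.

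The inertia groups at the primes of the box lie in $G_{K_1}\cap\ker\rho_0$ and generate $\Delta$.
This has two consequences.
First, $\cS$ is stable under $\F_2[\Delta]$, by \eqref{eq:conj}.
Second, $\Gamma$ projects onto $\Gamma_0=\rho_0(G_F)$.
Hence $\cS$, $\cY$ and $Z_1$ project onto the corresponding objects for $\Gamma_0$.

By Lemma \ref{lem:centre}, $Z_1\subset\tilde\rho([G_F,G_{K_1}])$.
Multiplication by $[G_F,G_{K_1}]$ preserves goodness and the class $[g]$.
It therefore suffices to fix $g$ as in the theorem, put $t=\tr\tilde\rho(g)$, and show that $\ell(tz)$ is $\epsilon$-regular for all but a proportion $\epsilon$ of $z\in Z_1$.

Let $\bar\ell$ be the composite of $\ell$ with the augmentation $\ol\Lambda\to\F$.
We can compute $c(\fP_0\fq)$ for primes $\fq$ from either $\rho$ or $\rho_0$.
By Chebotarev's theorem, this gives
\[
\bar\ell(\tr\rho(h))=\ell_0\bigl(T^0_{\fP_0}\tr\rho_0(h)\bigr)\qquad(h\in G_F).
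\]
By the choice of $\nu$, there is $\fn$ of class $\kappa$ with $\ell_0(T^0_\fn)\neq0$.
We may take $\fn$ squarefree, since $(T^0_\fp)^2\in\F$.
The group $\Gamma_0/\Gamma_0^2$ is a quotient of $\cC_{\Sigma_0}$, and $[\fP_0][g]=\kappa$.
So Lemma \ref{lem:span} for $\Gamma_0$ shows that $T^0_\fn$ lies in the span of the image of $T^0_{\fP_0}\,tZ_1$ in $R_0$.
Therefore $z\mapsto\bar\ell(tz)$ is not identically zero on $Z_1$.

By Lemma \ref{lem:walk}, for all but a proportion $\epsilon/2$ of $z$ there are $w_i=s_iy_i$ such that
\[
P_z(u_1,\dots,u_r)=\ell\Bigl(tz\prod_{i=1}^r(1+u_iw_i)\Bigr)
\]
is a unit at $(1,\dots,1)$.
Thus this multilinear polynomial over $\ol\Lambda$ has a unit coefficient.

Let $Z_2\subset Z_1$ be generated by the elements $1+usy$ with $u\in\fI$.
Since $\bar\ell$ kills $\fI\cR$, the same $w_i$ work for all elements of $zZ_2$.
This coset is a disjoint union of cosets of the image of the homomorphism
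\[
\fI^r\longrightarrow Z_2,\qquad(u_i)\longmapsto\prod_i(1+u_iw_i).
\]
On each of them, Theorem \ref{thm:zeros} shows that the proportion of values which are not $\epsilon$-regular is at most $\epsilon/2$. \qed

\section{Equidistribution and the density theorem}\label{sec:equi}

Fix $n\geq1$ and $\eta>0$.
Implied constants may depend on them.
Put
\[
\cL=\log\log X,\qquad B_1=\exp(\cL^4),\qquad B_2=\exp(\cL^{10}).
\]
A \emph{cell} is an interval $(2^{i/(n+1)},2^{(i+1)/(n+1)}]$.
A prime lies in a cell if its norm does.
A cell is \emph{large} if it meets $[X^\eta,X]$.

\begin{thm}\label{thm:equi}
For large $X$, there are a rational prime $q^*$, tending to infinity with $X$, and a set $\cB$ of squarefree ideals with the following properties.
\begin{itemize}
\item[(1)] Only $o(X)$ squarefree ideals of norm at most $X$ have a divisor in $\cB$.
\item[(2)] Let $(\fm,\kappa)$ be relevant, with $\N\fm\leq X$ and $\fm\notin\cB$.
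Take a box of rank $n$ whose primes have norm at most $B_1$ and do not divide $q^*$.
Let $\fq\notin\Sigma$ be a uniformly random good prime in a large cell, and let $g$ be a Haar-random good element of $G_F$.
Then the laws of $([\fq],T_\fq)$ and $([g],\tr\rho(g))$ differ by $O(e^{-\cL^3/2})$ in total variation.
\end{itemize}
\end{thm}

The fields cut out by $\rho$ may have large degree and conductor.
We compare the fields belonging to two values of $\fm$ which differ in one prime, and so reduce to fields of bounded degree.

\subsection{Effective Chebotarev theorems}

We use two known results.

(A) (Lagarias--Odlyzko \cite{LO}, Stark \cite[Theorem 3]{St}.)
Let $M\supset F$ be Galois over $\Q$, of degree $d$ and absolute discriminant $D_M$.
Let $\mathcal K$ be a conjugacy class of $\mathrm{Gal}(M/F)$.
If $\log H\geq10d(\log D_M)^2$, the number of primes of norm at most $H$ with Frobenius class $\mathcal K$ is
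\[
\frac{|\mathcal K|}{[M:F]}\mathrm{Li}(H)+O\bigl(H^\beta+He^{-c\sqrt{(\log H)/d}}\bigr),
\]
with absolute constants.
The term $H^\beta$ occurs only if $\zeta_M$ has an exceptional zero $\beta$.
In that case $\beta$ is a zero of the $L$-function of a quadratic subfield of $M$.

(B) (Lemke Oliver--Smith \cite[\S1.2]{LS}.)
Fix $d$.
For $0<\alpha<1$ and large $Q$, all but $Q^{O(\alpha)}(\log Q)^{O(1)}$ nontrivial Galois extensions $M/F$ with $[M:F]\leq d$ and $D_M\leq Q$ have the following property.
For every faithful irreducible character $\chi$ of $\mathrm{Gal}(M/F)$ and every $H\geq(\log Q)^{2+d/(2\alpha)}$,
\[
\Bigl|\sum_{\N\fq\leq H}\chi(\Fr_\fq)\Bigr|\leq\frac H{\log H}\,e^{-c\sqrt{\alpha\log H}}.
\]
The sum is over unramified primes.
The constants, including $c>0$, depend only on $F$ and $d$, and not on $\alpha$.

\subsection{Proof of Theorem \ref{thm:equi}}

\subsubsection{Reduction to characters}

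Choose $2n$ distinct special primes $\fp_{i,0},\fp_{i,1}$ of norm at most $B_1$.
There are $\exp(O(\cL^4))$ choices.
Let $K$ be the compositum of $K_1$ and the field cut out by $\delta$.
It depends only on these primes, and $[K:F]=O(1)$.

Consider the maximal Galois extension of $K$ which is unramified above all primes of $F$ of norm greater than $X$, and in whose group all squares are central of order at most $2$.
Let $\Pi\subset\cG$ be its Galois groups over $K$ and over $F$.
They are finite.
Let $\Phi\subset\Pi$ be the subgroup generated by squares.
By Lemma \ref{lem:heis}, the maps $\rho$ and $[\,\cdot\,]$ of any box with these primes factor through $\cG$.

For a prime $\fr$ unramified in $K$, let $N_\fr\subset\Pi$ be the normal subgroup of $\cG$ generated by inertia at $\fr$.
For a set $\Sigma'$ containing $S$ and the chosen primes, put $N^{\Sigma'}=\prod_{\fr\notin\Sigma'}N_\fr$.
Then $\Pi/N^{\Sigma'}$ has $O(|\Sigma'|)$ generators and order $\exp(O(|\Sigma'|^2))$.

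Fix a representative $g_1$ of each good coset of $\Pi$.
Let $\gamma$ be the odd part of $g_1$, and let $Y$ be the centralizer of $\gamma$ in $\Pi$.
Let $N,N'\subset\Pi$ be normal in $\cG$, and let $g\in g_1Y$.
The odd parts of the elements of $gN$ are $N$-conjugate to $\gamma$, by Schur--Zassenhaus.
This and the standard properties of coprime action give
\begin{equation}\label{eq:coprime}
gN=\bigsqcup_{h\in N/(Y\cap N)}hg(Y\cap N)h^{-1},\qquad Y\cap NN'=(Y\cap N)(Y\cap N').
\end{equation}

By a \emph{symbol} we mean a homomorphism $\vartheta\colon Y\to\{\pm1\}$ invariant under conjugation by $g_1$.
It defines a function on $\cG$, given by $\vartheta(hg_1yh^{-1})=\vartheta(y)$ for $h\in\Pi$, $y\in Y$, and by zero off $g_1\Pi$.
We say that $\vartheta$ \emph{kills} $N$ if it is trivial on $Y\cap N$.
By \eqref{eq:coprime}, the function $\vartheta$ is $N$-invariant if it kills $N$.
Otherwise it has mean zero on every coset of $N$.

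Let $\E_\cG$ be the mean over $\cG$.
For a large cell $I$, let $\E_I$ be the mean over all primes $\fq$ in $I$ and all conjugates of a chosen Frobenius element at $\fq$.
Each function below is $N_\fq$-invariant for all but $O(\cL)$ of these primes, and those primes contribute negligibly.

Suppose that $\fm$ has at most $2\cL$ prime factors.
We claim that (2) follows from
\begin{equation}\label{eq:bias}
|\E_I\vartheta-\E_\cG\vartheta|\leq e^{-\cL^3}\qquad\text{for every $g_1$ and every symbol $\vartheta$ killing $N^\Sigma$.}
\end{equation}
Indeed, for $y\in Y$ the matrix $\rho(y)$ is a scalar, as in the proof of Lemma \ref{lem:span}.
So at $hg_1yh^{-1}$ the pair $([\,\cdot\,],\tr\rho)$ has the value $([g_1][y],\rho(y)\tr\rho(g_1))$.
This value is determined by the symbols killing $N^\Sigma$.
They form a group of order $\exp(O(\cL^2))$.
Fourier inversion on each of the $O(1)$ good cosets now gives (2).

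\subsubsection{Symbols ramified only at small primes}

By the Landau--Page theorem, at most one real primitive Dirichlet character of conductor at most $\exp(\cL^{11})$ has a real zero greater than $1-c\cL^{-11}$.
Let $q^*$ be the largest prime factor of its conductor.
If there is no such character, let $q^*$ be any prime greater than $X$.
In either case $q^*\to\infty$.

Put into $\cB$ every squarefree ideal which has more than $2\cL$ prime factors, or more than $(\log\cL)^2$ prime factors of norm at most $B_2$, or a prime factor dividing $q^*$.
By the Tur\'an--Kubilius inequality, these ideals satisfy (1).

Let $\fm$ be none of these ideals.
Suppose that $\vartheta$ kills $N^\Sigma$, and kills $N_\fr$ for all $\fr\mid\fm$ with $\N\fr>B_2$.
By \eqref{eq:coprime}, it factors through a field whose Galois closure $M$ over $\Q$ satisfies
\[
[M:\Q]\leq\exp(O((\log\cL)^4)),\qquad\log D_M=(\log X)^{o(1)}.
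\]
The quadratic subfields of $M$ have discriminant at most $\exp(\cL^{11})$ and prime to $q^*$.
Thus (A) gives \eqref{eq:bias} for $\vartheta$.

\subsubsection{Symbols ramified at a large prime}

Fix a squarefree $\fm'$ of norm at most $X$ with at most $2\cL$ prime factors.
Given the $2n$ special primes, let $\Sigma'$ consist of these primes, the primes of $S$, and the divisors of $\fm'$.
Let $\fr\nmid\fm'$ be a prime with $B_2<\N\fr\leq X$.
Call $\fr$ \emph{biased for $\fm'$} if, for some choice of the $2n$ primes, of $g_1$ and of $I$, there is a symbol $\vartheta_\fr$ such that
\[
\text{$\vartheta_\fr$ kills $N^{\Sigma'\cup\{\fr\}}$ but not $N_\fr$,}\qquad|\E_I\vartheta_\fr|>e^{-\cL^3}.
\]

\begin{lem}\label{lem:biased}
At most $\exp(O(\cL^9))$ primes are biased for $\fm'$.
\end{lem}
\begin{proof}
There are $\exp(O(\cL^4))$ choices of the $2n$ primes, $g_1$ and $I$, so we may fix them.
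For a symbol $\vartheta$, define a character of $\Phi$ by
\[
\vartheta_\Phi(z)=\vartheta\Bigl(\prod_{h\in\langle\gamma\rangle}hzh^{-1}\Bigr).
\]
It agrees with $\vartheta$ on $Y\cap\Phi$.
The function $Q_\vartheta(h)=\vartheta_\Phi(h^2)$, written additively, is a quadratic form on $\Pi/\Phi$.
It is additive in $\vartheta$, and it factors through $\Pi/\Phi N$ if $\vartheta$ kills $N$.

The image of $N_\fr$ in $\Pi/\Phi$ has dimension at most $[K:F]$.
Hence
\[
Q_{\vartheta_\fr}=Q_\fr^0+(\text{a sum of at most $[K:F]$ products of two linear forms}),
\]
where $Q^0_\fr$ is a form on $\Pi/\Phi N^{\Sigma'}$.
There are $\exp(O(\cL^2))$ possibilities for $Q^0_\fr$, so we may fix it as well.

Take two such primes $\fr\neq\fr'$, and put $\vartheta=\vartheta_\fr\vartheta_{\fr'}$.
Then $Q_\vartheta$ depends on $O(1)$ linear forms.
So it vanishes on a subgroup $\Pi'\supset\Phi$ of index $O(1)$ which is normal in $\cG$.
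The group $\Pi'/\ker\vartheta_\Phi$ has exponent $2$.
Hence $\vartheta|_{Y\cap\Pi'}$ extends to a character of $\Pi'$.
The normal core of its kernel has index $O(1)$ in $\cG$, and $\vartheta$ kills it.
Since $\vartheta$ also kills $N^{\Sigma'\cup\{\fr,\fr'\}}$, the function $\vartheta$ factors through a Galois extension of $F$ of degree $O(1)$ and discriminant $X^{O(1)}$.

Moreover, $\vartheta$ does not kill $N_\fr$, so it has mean zero on every coset of $N_\fr$.
Its average under conjugation is therefore a linear combination, with bounded coefficients, of $O(1)$ irreducible characters ramified at $\fr$.

Apply (B) with $Q=X^{O(1)}$ and $\alpha=\cL^9/\log X$.
There are $\exp(O(\cL^9))$ exceptional fields, and $\exp(O(\cL^9))$ primes ramify in them.
Discard those primes.
For the remaining $\fr\neq\fr'$ we obtain $\E_I(\vartheta_\fr\vartheta_{\fr'})\ll e^{-\cL^4}$.
If $b$ primes remain, the Cauchy--Schwarz inequality gives, for suitable signs,
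\[
b^2e^{-2\cL^3}\leq\E_I\Bigl(\sum_\fr\pm\vartheta_\fr\Bigr)^2\leq b+O(b^2e^{-\cL^4}).
\]
Thus $b\leq2e^{2\cL^3}$.
\end{proof}

Add to $\cB$ all ideals $\fm'\fr$ with $\fr$ biased for $\fm'$.
To count their squarefree multiples $\mathfrak e\fr$ of norm at most $X$ with at most $2\cL$ prime factors, choose $\mathfrak e$, then $\fm'\mid\mathfrak e$, and then $\fr$.
The count is
\[
\ll(X/B_2)\,4^{\cL}\exp(O(\cL^9))=o(X).
\]
This proves (1).

Finally, let $\fm\notin\cB$, and let $\vartheta$ be a symbol killing $N^\Sigma$ which does not kill $N_\fr$ for some $\fr\mid\fm$ with $\N\fr>B_2$.
Then $\E_\cG\vartheta=0$, and $\fr$ is not biased for $\fm/\fr$.
So \eqref{eq:bias} holds for $\vartheta$ as well. \qed

\subsection{Proof of Theorem \ref{thm:coeff}}\label{sec:count}

Let $\epsilon>0$, and take $n$ from Theorem \ref{thm:traces}.
Good primes have positive density.
By the Tur\'an--Kubilius inequality, we can choose $\eta$ so that, for large $X$, all but $\epsilon X$ ideals of norm at most $X$ have a good prime factor in a large cell.

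Choose disjoint unions of cells $J_1,\dots,J_n\subset(e^{\cL^3},B_1]$ such that the sum of $1/\N\fp$ over the special primes in each $J_i$ tends to infinity.
Apart from $(\epsilon+o(1))X$ exceptions, an admissible $\fd$ with $\N\fd\leq X$ has the following properties:
\begin{itemize}
\item it has a special prime factor in each $J_i$, and a good prime factor in a large cell;
\item it is prime to $q^*$ and has no divisor in $\cB$;
\item no cell beyond $e^{\cL^3}$ contains two of its prime factors.
\end{itemize}
The last property fails for $\ll X\sum_{i>\cL^3}i^{-2}$ ideals.

For such a $\fd$, let $I_i$ be the first cell of $J_i$ containing a special prime factor $\fp_i$.
Let $I$ be the first large cell containing a good prime factor $\fq$.
Write $\fd=\fm\fp_1\cdots\fp_n\fq$.
Let $P_i$ be the set of special primes in $I_i$ not dividing $q^*$, and let $P$ be the set of good primes in $I$.
None of these primes divides $\fm$.
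Call $\fm P_1\cdots P_nP$ the \emph{block} of $\fd$.
All members of a block give the same data $(\fm,I_1,\dots,I_n,I)$, so distinct blocks are disjoint.
Their members have norm at most $2X$.
Their total size is therefore at most $c_FX$, where $c_F$ depends only on $F$.

Fix a block.
If a member $\fm\fn$ is admissible, then $(\fm,[\fn])$ is relevant.
For each relevant $\kappa$, Proposition \ref{prop:tile} covers $\prod P_i$ by disjoint boxes, apart from a proportion $O(e^{-\cL^3/2})$.
Here we used $|P_i|\geq e^{\cL^3-O(\log\cL)}$ and $|\Sigma_0|=O(\cL)$.

For each box and each $\fq\in P$, the function $\mathbf c(\fq)\in\Lambda$ is a lift of $\ell(T_\fq)$.
Theorems \ref{thm:traces} and \ref{thm:equi} therefore give, for uniformly random $(x,\fq)\in V\times P$,
\[
\Pr\bigl([\fP_x\fq]=\kappa,\ C(\fm\fP_x\fq)=0\bigr)\leq2\epsilon\Pr\bigl([\fP_x\fq]=\kappa\bigr)+O(e^{-\cL^3/2}).
\]
Sum over the boxes, and then over the $\exp(O(\cL))$ relevant classes $\kappa$.
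We find that the admissible ideals with $C(\fd)=0$ form a proportion at most $2\epsilon+o(1)$ of the block, uniformly in the block.
Hence their total number is at most $((1+2c_F)\epsilon+o(1))X$.
As $\epsilon$ is arbitrary, the theorem follows. \qed

\section{Zeros of elements of group rings}\label{sec:zeros}

It remains to prove the following result.
It uses only the definitions of $\Lambda$, $\ol\Lambda$ and $\fI$.

\begin{thm}\label{thm:zeros}
Let $r\geq1$ and $\epsilon>0$, and let $n=\dim V$ be sufficiently large in terms of $r$, $\epsilon$ and $\cO$.
Let $P\in\ol\Lambda[u_1,\dots,u_r]$ have degree at most one in each variable, and suppose that some coefficient of $P$ is a unit.
Then $P(u)$ is $\epsilon$-regular for all $u\in\fI^r$ outside a proportion $\epsilon$.
\end{thm}

For a subspace $W\subset V$, restriction of functions gives maps $\Lambda(V)\to\Lambda(W)$ and $\ol\Lambda(V)\to\ol\Lambda(W)$.
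Translation multiplies each character by a sign.
Hence
\begin{equation}\label{eq:diff}
\phi(\,\cdot+x)-\phi\in2\Lambda\qquad(\phi\in\Lambda,\ x\in V).
\end{equation}
In particular, the restrictions of $\phi$ to the cosets of $W$ all have the same reduction in $\ol\Lambda(W)$.

\subsection{Products with few zeros}

On $\F_2^{em}$, with coordinates regarded as integers in $\{0,1\}$, put
\[
\tau_{e,m}(x)=\sum_{i=1}^mx_{i,1}\cdots x_{i,e}.
\]
Since $2x_{i,j}=1-(-1)^{x_{i,j}}$, the function $2^e\tau_{e,m}$ lies in $\Lambda$, and its reduction lies in $\fI$.
We write $\mu$ for normalized counting measure.

\begin{lem}\label{lem:product}
Let $b\geq0$, $e\geq1$ and $\beta>0$.
There are $m_1,\dots,m_b$ with the following property.
Put $W=\bigoplus_i\F_2^{em_i}$, and let $\tau_i$ be $\tau_{e,m_i}$ on the $i$-th summand.
Suppose that $\phi,h\in\Lambda(W)$ and that
\[
\phi\equiv v\prod_{i=1}^b(2^e\tau_i)\bmod\varpi\Lambda(W),\qquad v\in\cO^\times .
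\]
Then, with $B=\{x\mid h(x)\in2^e\cO\}$, we have
\[
\mu\{x\in B\mid\phi(x)\notin2^{be}\varpi\cO\}\geq2^{-b}\mu(B)-\beta.
\]
\end{lem}
\begin{proof}
The case $b=0$ is clear.
For $b\geq1$, take $m_1,\dots,m_{b-1}$ from the case $b-1$ with the same $e$ and $\beta$.
Write $W=W'\oplus\F_2^{em}$, where $m=m_b$ is to be chosen.
Write $\phi=v\prod(2^e\tau_i)+\varpi\phi_1$.
Consider the map
\[
H\colon\F_2^{em}\longrightarrow\bigl(\Lambda(W')/2^e\Lambda(W')\bigr)^2,\qquad z\longmapsto(\phi_1(\cdot,z),h(\cdot,z)).
\]
By \eqref{eq:diff}, all $e$-fold differences of $H$ vanish.

We use the estimate of Babai, Nisan and Szegedy \cite{BNS} for the generalized inner product, in the language of Gowers norms.
For every character $\vartheta$ of the target of $H$, repeated use of the Cauchy--Schwarz inequality gives
\[
\bigl|\E_z\,(-1)^{\tau_b(z)}\vartheta(H(z))\bigr|\leq\|(-1)^{\tau_b}\,\vartheta\circ H\|_{U^e}=\|(-1)^{\tau_b}\|_{U^e}=\|(-1)^{x_1\cdots x_e}\|_{U^e}^m .
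\]
The last quantity tends to $0$ as $m\to\infty$, and the target of $H$ does not depend on $m$.
Hence, for large $m$, all but a proportion $\beta$ of the points $z$ can be matched in disjoint pairs $\{z,z'\}$ with $H(z)=H(z')$ and $\tau_b(z)-\tau_b(z')$ odd.

For such a pair, the slices $B_z,B_{z'}\subset W'$ coincide, and
\[
\phi'=2^{-e}\bigl(\phi(\cdot,z)-\phi(\cdot,z')\bigr)
\]
is an element of $\Lambda(W')$ congruent to $v\prod_{i<b}(2^e\tau_i)$ modulo $\varpi\Lambda(W')$.
By induction, $\phi'(x')\notin2^{(b-1)e}\varpi\cO$ on a subset of $B_z$ of measure at least $2^{1-b}\mu(B_z)-\beta$.
At each such $x'$, one of $\phi(x',z)$ and $\phi(x',z')$ lies outside $2^{be}\varpi\cO$.
Summing over the pairs, we get measure at least $\frac12\bigl(2^{1-b}(\mu(B)-\beta)-\beta\bigr)\geq2^{-b}\mu(B)-\beta$.
\end{proof}

\begin{lem}\label{lem:constant}
Given $s$ and $d$, let $\dim V$ be sufficiently large.
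Then any $s$ elements of $\ol\Lambda(V)$ restrict to elements of $\F$ on some common subspace of dimension $d$.
\end{lem}
\begin{proof}
Suppose that they do so on a subspace $U$ with $\dim U<d$.
Let $x\notin U$, and let $\sigma$ be the nontrivial character of $U+\F_2x$ trivial on $U$.
The restriction of $f=\sum_{\chi\in\Delta}f_\chi\chi$ to $U+\F_2x$ is
\[
f|_U+(\sigma-1)D_xf,\qquad D_xf=\sum_{\chi(x)=-1}f_\chi\,\chi|_U\in\ol\Lambda(U).
\]
In characteristic $2$, the map $x\mapsto D_xf$ is additive on $V$.
If $|V|>|U|\,|\ol\Lambda(U)|^s$, then some $x\notin U$ has $D_xf=0$ for all $s$ elements $f$.
Start from $U=0$ and repeat.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zeros}}

Write $P=\sum_JP_J\prod_{i\in J}u_i$.
Choose $J$ minimal such that $P_J$ is a unit.
After renumbering, $J=\{1,\dots,b\}$.
If $b=0$, then $P(u)$ is a unit for all $u\in\fI^r$, and its lifts have no zeros.
So let $b\geq1$.

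Choose $l$ with $(1-2^{-r})^l\leq\epsilon/2$, and put $\beta=\epsilon/(2l)$.
Define $e_1=1$ and $e_{j+1}=re_j+1$.
For $j\leq l$, let $W_j$ be the space given by Lemma \ref{lem:product} for $b$, $e_j$ and $\beta$, with its functions $\tau_i$.
Let $N$ be a large integer.
By Lemma \ref{lem:constant}, if $n$ is large, then $V$ contains a direct sum of $N$ copies of each $W_j$ on which all coefficients of $P$ restrict to constants.

Call a copy $W$ of $W_j$ \emph{successful} for $u\in\fI^r$ if
\[
u_i|_W=\ol{2^{e_j}\tau_i}\quad(i\leq b),\qquad u_i|_W=0\quad(i>b).
\]
The restriction map from $\fI(V)$ to the product of the $\fI(W)$ over all the copies is additive and surjective.
So, for uniformly random $u$, the copies are successful independently.
Each has a positive probability of success which does not depend on $N$.
For large $N$, with probability at least $1-\epsilon$, every $W_j$ has a successful copy.

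Fix such a $u$, and let $\phi\in\Lambda$ be any lift of $P(u)$.
Put $B_j=\{x\in V\mid\phi(x)\in2^{e_j}\cO\}$.
By the minimality of $J$, the restriction of $P(u)$ to a successful copy $W$ of $W_j$ is a nonzero scalar multiple of $\prod_{i\leq b}\ol{2^{e_j}\tau_i}$.
By \eqref{eq:diff}, Lemma \ref{lem:product} applies with $h=\phi$ on every coset of $W$.
Since $B_{j+1}\subset B_j$ and $2^{e_{j+1}}\cO\subset2^{be_j}\varpi\cO$, we obtain
\[
\mu(B_{j+1})\leq(1-2^{-r})\mu(B_j)+\beta .
\]
Hence $\mu(B_{l+1})\leq(1-2^{-r})^l+l\beta\leq\epsilon$.
Every zero of $\phi$ lies in $B_{l+1}$, so $P(u)$ is $\epsilon$-regular. \qed

\end{document}
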